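\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\tmix}{t_{\rm mix}}

\title{Mass generation and polynomial mixing\\
for the critical long-range Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Glauber dynamics of the Ising model on $\Z^d$ with ferromagnetic
couplings of order $|x|^{-d-\alpha}$. For every $\alpha\in(0,1)$, we prove that
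the critical dynamics in a box of side $R$ mixes in time polynomial in $R$,
uniformly in the boundary condition. This includes Dyson's chain with
$\frac12<\alpha<1$, which lies below its upper critical dimension. With free
boundary conditions, the relaxation time is bounded for $\beta<\beta_c$, lies
between two powers of $R$ at $\beta_c$, and has logarithm of order
$R^{d-\alpha}$ for every $\beta>\beta_c$. Above the upper critical dimension we
prove that the relaxation time is comparable to the susceptibility, and we
identify the dynamical exponent as $z=\alpha$. For the hierarchical model we
obtain an explicit polynomial bound for all $0<\alpha<d$. The proofs use the mass
generation mechanism that Michta, Park and Slade found for free boundary
conditions. We erase the couplings one length scale at a time, and show that the
mass created in this way pays for the entropy lost in erasing them.
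\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Critical slowing down of the long-range Ising model}

Slowly decaying couplings allow the Ising model to order even in one dimension
\cite{Dys69}. Let $d\ge1$ and $0<\alpha<d$. Let $J:\Z^d\to[0,\infty)$ be an even
function with $J(0)=0$ and
\begin{equation}\label{eq:J}
  c_J|x|^{-d-\alpha}\le J(x)\le C_J|x|^{-d-\alpha}\qquad(x\ne0),
\end{equation}
where $c_J>0$ and $|x|=\max_i|x_i|$. Given a finite set $\Lambda\subset\Z^d$, an
inverse temperature $\beta>0$ and a field $h\in\R^\Lambda$, the \emph{long-range
Ising model} is the probability measure
\begin{equation}\label{eq:mu}
  \mu_{\Lambda,\beta,h}(\sigma)\propto
  \exp\Big(\frac\beta2\sum_{x,y\in\Lambda}J(x-y)\sigma_x\sigma_y
  +\sum_{x\in\Lambda}h_x\sigma_x\Big)
  \qquad(\sigma\in\{\pm1\}^\Lambda).
\end{equation}
There is a critical point $\beta_c\in(0,\infty)$. For $\alpha<2$ the upper
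critical dimension is $2\alpha$ \cite{FMN72,AF88}. The case $d=1$ is
\emph{Dyson's chain}. It is predicted to have classical exponents for
$\alpha<\frac12$, and a non-Gaussian critical point for $\frac12<\alpha<1$.
For long-range $|\varphi|^4$ models slightly below the upper critical
dimension, non-classical exponents are proved in \cite{Sla18}.

Our subject is the time that the Glauber dynamics needs to reach equilibrium in
a box of side $R$. The expected picture is the following \cite{HH77,LS12}.
\begin{itemize}
\item For $\beta<\beta_c$, the relaxation time stays bounded as $R\to\infty$.
\item At $\beta_c$, it grows like $R^z$, where $z$ is the \emph{dynamical
critical exponent}. Above the upper critical dimension it should be
proportional to the susceptibility.
\item For $\beta>\beta_c$ and free boundary conditions, it is exponential in the
energy of an interface.
\end{itemize}

The first point is known for general ferromagnets \cite{BD24}. Polynomial upper
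bounds at the critical point are much rarer. They have been proved for the
complete graph \cite{LLP10}, for trees \cite{DLP10}, for graphs of bounded degree
at the tree threshold (see \cite{Pei26} and its references), for the weakly
coupled hierarchical $|\varphi|^4$ model in dimension $4$ \cite{BB20}, and for
ferromagnets whose susceptibility obeys a mean-field bound \cite{BD24}. Below the
upper critical dimension, the only polynomial bounds we know of are for planar
models, starting with the theorem of Lubetzky and Sly \cite{LS12}. They rest on
crossing estimates which have no counterpart for long-range couplings.

We prove the following.
\begin{itemize}
\item For $\alpha<1$ and every $d\ge1$, all three regimes occur, with polynomial
upper and lower bounds at $\beta_c$. This covers Dyson's chain for all
$\alpha\in(0,1)$.
\item For $\alpha<\min\{2,d/2\}$, the relaxation time is comparable to the
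susceptibility and $z=\alpha$. When $\alpha\ge1$ this uses the infrared bound.
\item For the hierarchical model, the critical dynamics mixes in polynomial time
for all $\alpha<d$.
\end{itemize}
We do not determine $z$, or prove that it exists, when $\alpha\ge d/2$.

\medskip\noindent{\bf Notation.} Unless stated otherwise, $c$ and $C$ are positive
constants which depend only on $d$ and $J$ and may change from line to line. We
write $f\asymp g$ when $cg\le f\le Cg$. For a matrix, $\|\cdot\|$ is the operator
norm on $\ell^2$. We use the boxes $\Lambda_R=\{0,\dots,R-1\}^d$ and
$B_\ell=\{x:|x|\le\ell\}$.

\subsection{The dynamics and the susceptibility}\label{sec:defs}

Let $\mu$ be a strictly positive probability measure on $\{\pm1\}^\Lambda$. We
write $\mu_x$, $\Var_x$ and $\Ent_x$ for expectation, variance and entropy
conditional on the spins other than $\sigma_x$, where
$\Ent_\mu f=\mu(f\log f)-\mu(f)\log\mu(f)$. In the \emph{Glauber dynamics}, each
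spin is resampled from its conditional law at rate $1$. The generator is
$\sum_x(\mu_x-1)$.

The \emph{relaxation time} $\trel(\mu)$ and the \emph{entropy factorisation
constant} $\tau(\mu)$ are the least constants such that
\begin{equation}\label{eq:ineqs}
  \Var_\mu f\le\trel\sum_x\mu(\Var_xf),\qquad
  \Ent_\mu f\le\tau\sum_x\mu(\Ent_xf),
\end{equation}
for all $f$ and for all $f>0$, respectively. The \emph{mixing time} $\tmix(\mu)$
is the first time at which the law of the dynamics is within total variation
distance $\frac14$ of $\mu$, from every initial state. With
$\mu_{\min}=\min_\sigma\mu(\sigma)$, the standard relations between these
quantities are \cite{CMT15,LP17}
\begin{equation}\label{eq:relations}
  \trel\le\tau,\qquad
  \trel\log2\le\tmix\le
  \min\big\{\tau\log(8\log\mu_{\min}^{-1}),\ \trel\log(4\mu_{\min}^{-1})\big\}.
\end{equation}
For a product measure, $\tau=1$.

\emph{Free boundary conditions} (FBC) correspond to $h=0$. A general
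\emph{boundary condition} is a field
$h_x=\beta\sum_{y\notin\Lambda}J(x-y)\eta_y$ with $\eta_y\in[-1,1]$. In this case
$\log\mu_{\min}^{-1}\le C(1+\beta)|\Lambda|$, and the log-Sobolev constant is
also at most a $\beta$-dependent multiple of $\tau$.

We define the finite-volume and infinite-volume \emph{susceptibilities} by
\begin{equation}
  \chi_\Lambda(\beta)=
  \big\|\big(\mu_{\Lambda,\beta,0}(\sigma_x\sigma_y)\big)_{x,y\in\Lambda}\big\|,
  \qquad
  \chi(\beta)=\sum_{x\in\Z^d}G_\beta(x),
\end{equation}
where $G_\beta(x)=\lim_{\Lambda\uparrow\Z^d}\mu_{\Lambda,\beta,0}(\sigma_0\sigma_x)$.
The critical point is $\beta_c=\sup\{\beta:\chi(\beta)<\infty\}$. A linear
function $f=\sum_xv_x\sigma_x$ has $\Var_xf\le v_x^2$, so \eqref{eq:ineqs} gives
\begin{equation}\label{eq:linear}
  \trel(\mu_{\Lambda,\beta,0})\ge\chi_\Lambda(\beta)\ge1 .
\end{equation}

\subsection{Main results}

\subsubsection{Polynomial mixing at the critical point}

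The first theorem is our principal result. It reverses \eqref{eq:linear} up to a
power, and assumes nothing about $J$ beyond \eqref{eq:J}.

\begin{theorem}[Polynomial mixing]\label{thm:poly}
Let $d\ge1$ and $0<\alpha<1$. There are constants $A$ and $C$ such that, for all
$\beta\le\beta_c$, all finite $\Lambda\subset\Z^d$ and all $h\in\R^\Lambda$,
\begin{equation}\label{eq:poly}
  \tau(\mu_{\Lambda,\beta,h})\le C\,\chi_\Lambda(\beta)^A .
\end{equation}
At $\beta=\beta_c$, in the box $\Lambda_R$ with $R\ge2$ and with any boundary
condition,
\begin{equation}\label{eq:poly-box}
  \trel\le CR^{\alpha A},\qquad \tmix\le CR^{\alpha A}\log R ,
\end{equation}
and with FBC also $\trel\ge cR^\alpha$.
\end{theorem}

The closest earlier result is that of Bauerschmidt and Dagallier \cite{BD24}.
After a normalisation of the couplings, they bound the inverse log-Sobolev
constant of any ferromagnet by
\begin{equation}\label{eq:BD}
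  \frac12+\int_0^\beta\exp\Big(2\int_0^t\chi(s)\,ds\Big)dt .
\end{equation}
This is polynomial in $(\beta_c-\beta)^{-1}$ if $\chi(\beta)\le D/(\beta_c-\beta)$.
It is a stretched exponential if $\chi$ diverges with an exponent $\gamma>1$, as
is predicted for Dyson's chain with $\frac12<\alpha<1$. In that range the bubble
diagram $\sum_xG_{\beta_c}(x)^2$ is infinite, by Theorem~\ref{thm:box}(ii) below
and the Cauchy--Schwarz inequality, so the usual route to a mean-field bound is
closed. The proof of Theorem~\ref{thm:poly} uses no information about the rate at
which $\chi(\beta)$ diverges.

The next theorem shows that polynomial mixing stops exactly at $\beta_c$.

\begin{theorem}[The ordered phase]\label{thm:ordered}
Let $d\ge1$, $0<\alpha<1$ and $\beta>\beta_c$. In $\Lambda_R$ with FBC, for all
large $R$ and with $\beta$-dependent constants,
\begin{equation}
  \log\trel\asymp\log\tmix\asymp R^{d-\alpha}.
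\end{equation}
\end{theorem}

\subsubsection{The dynamical exponent above the upper critical dimension}

For $\alpha\ge1$ we assume the \emph{infrared bound}
\begin{equation}\label{eq:IR}
  0\le\hat G_\beta(\xi)\le C|\xi|^{-\alpha}
  \qquad(\xi\in[-\pi,\pi]^d,\ \tfrac12\beta_c\le\beta<\beta_c).
\end{equation}
For $\alpha<2$ it holds by reflection positivity for the standard choice
$J(x)=\|x\|_1^{-d-\alpha}$; see \cite{FILS78,AF88,Pan23}.

\begin{theorem}[The exponent $z=\alpha$]\label{thm:sharp}
Let $0<\alpha<\min\{2,d/2\}$. If $\alpha\ge1$, assume also \eqref{eq:IR}. Then,
for all $\beta\le\beta_c$ and all finite $\Lambda\subset\Z^d$,
\begin{equation}\label{eq:sharp}
  \chi_\Lambda(\beta)\le\trel(\mu_{\Lambda,\beta,0})
  \le\sup_h\tau(\mu_{\Lambda,\beta,h})\le C\chi_\Lambda(\beta).
\end{equation}
Uniformly in $R\ge1$ and $\beta\le\beta_c$,
\begin{equation}\label{eq:sharp-box}
  \trel(\mu_{\Lambda_R,\beta,0})\asymp\frac1{\beta_c-\beta+R^{-\alpha}} .
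\end{equation}
\end{theorem}

In this regime \eqref{eq:BD} gives $(\beta_c-\beta)^{-(2D-1)}$. That exponent
depends on the amplitude $D$ of the susceptibility, and it is remarked in
\cite{BD24} that it is not the expected one on a lattice.

\subsubsection{The hierarchical model}

Fix an integer $L\ge2$. A \emph{$j$-block} is a translate of $\Lambda_{L^j}$ by a
vector in $L^j\Z^d$. For $x,y\in\Lambda_{L^N}$, let $j_{xy}$ be the least $j$ such
that $x$ and $y$ share a $j$-block. The \emph{hierarchical model} on
$\Lambda_{L^N}$ is obtained from \eqref{eq:mu} by replacing $J(x-y)$ with
$L^{-(d+\alpha)j_{xy}}$ for $x\ne y$. Its critical point $\beta_c$ is the supremum
of those $\beta$ for which the susceptibility is bounded in $N$.

\begin{theorem}[Hierarchical polynomial mixing]\label{thm:hier}
Let $0<\alpha<d$, let $L\ge2$, and let $R=L^N$. For the hierarchical model with
$\beta\le\beta_c$ and any $h$,
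\begin{equation}
  \trel\le\tau\le R^{\kappa/\log L},\qquad
  \kappa=\frac{L^d-1}{L^{d-\alpha}-1}.
\end{equation}
At $\beta_c$ with FBC, $\trel\ge cR^\alpha$, with $c$ depending on $d,\alpha,L$.
\end{theorem}

This includes $d=3$ with $\alpha=2$, the hierarchical counterpart of the
three-dimensional nearest-neighbour model. The results of \cite{BB20} for the
$|\varphi|^4$ model are sharper, but they require $d=4$ and weak coupling.

\subsection{Open problems}

\noindent{\bf Problem 1.} Prove that $z$ exists for Dyson's chain with
$\frac12\le\alpha<1$, and compute or bound it. Our constant $A$ is far from
optimal.

\smallskip\noindent{\bf Problem 2.} Prove \eqref{eq:poly} for $d=2,3$ and
$\alpha\ge d/2$ in the long-range universality class.

\smallskip
For Problem~2 it would be enough to extend Theorem~\ref{thm:trunc}. The rest of
the proof of \eqref{eq:poly} does not use $\alpha<1$. Finite-range models lie
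outside our method, since they have no long couplings to erase.

\subsection{Structure of proof and guide to the paper}

We start from an observation of Michta, Park and Slade \cite{MPS23}. On a
hierarchical box of side $R$, the Laplacian with FBC differs from the periodic
one by a multiple of $R^{-\alpha}$ times the projection onto constant fields.
Thus the loss of the couplings that leave the box acts as a \emph{mass} of order
$R^{-\alpha}$ for the zero mode. In \cite{MPS23} this mass explains the shift of
the effective critical point of the $|\varphi|^4$ model. Here we create such
masses deliberately, at every scale, and use them to control the dynamics.

In Section~\ref{sec:removal} we show that the removal of couplings of total
weight $dt$ per site lowers $\log\sup_h\tau$ by at most a multiple of
$\chi_t\,dt$, where $\chi_t$ is the susceptibility at that stage. This criterion
is due in substance to Chen and Eldan \cite{CE22} and to \cite{BD24}. The bound
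\eqref{eq:BD} results from removing all couplings at the same rate. We remove the
longest couplings first. Those longer than $r$ have weight $t\asymp r^{-\alpha}$.
If their removal generates a mass of the same order, so that $\chi_t\le C/t$, then
the total cost is $O(\log\chi_\Lambda)$, and Theorem~\ref{thm:poly} follows. Above
the upper critical dimension, the generated mass equals the removed weight to
leading order. The cost is then $\log\chi_\Lambda+O(1)$, which gives
Theorem~\ref{thm:sharp}.

Section~\ref{sec:mass} states the estimates on the generated mass, and
Section~\ref{sec:main} deduces the main results from them. The estimates are
proved in Sections~\ref{sec:fbc}--\ref{sec:knabe}, by arguments with several
precedents. Section~\ref{sec:fbc} combines Dyson's recursion \cite{Dys69} with
Gaussian domination \cite{FSS76} and the Simon--Lieb criterion
\cite{Sim80,Lie80,DT16}. The use of the range of the interaction as a flow
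parameter, and percolation analogues of the equilibrium bounds of
Sections~\ref{sec:fbc}--\ref{sec:amplitude}, are due to Hutchcroft
\cite{Hut22,Hut25}. Section~\ref{sec:knabe} is a long-range version of Knabe's
local gap argument \cite{Kna88}; for finite-range systems, related arguments give
$z\ge2$ \cite{LL24,MSW25}.

\section{Removal of couplings}\label{sec:removal}

\subsection{Correlation inequalities}

A symmetric matrix $K$ on a finite set $\Lambda$ is \emph{ferromagnetic} if its
off-diagonal entries are nonnegative. We write
\begin{equation}
  \mu_{K,h}(\sigma)\propto e^{\frac12(\sigma,K\sigma)+(h,\sigma)},\qquad
  G_K(x,y)=\mu_{K,0}(\sigma_x\sigma_y),\qquad
  \tau^*(K)=\sup_h\tau(\mu_{K,h}).
\end{equation}
None of these depends on the diagonal of $K$. An even summable kernel $K$ on
$\Z^d$ defines the matrix $K(x-y)$ on each $\Lambda$. If it is ferromagnetic, we
write $G[K](x)$ for the increasing limit of $G_K(0,x)$ as $\Lambda\uparrow\Z^d$,
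and $\chi[K]=\sum_xG[K](x)$. Then $\|G_K\|\le\chi[K]$ in every finite volume.

We use the following known facts about ferromagnetic $K$.
\begin{itemize}
\item[(F1)] \emph{Griffiths and FKG inequalities} \cite{FV17}. At $h=0$,
products of spins have nonnegative means and covariances, and their means
increase with $K$ and $\Lambda$. For every $h$, increasing functions are
nonnegatively correlated.
\item[(F2)] \emph{The Ding--Song--Sun inequality} \cite[Corollary~1.3]{DSS23}.
For every $h\in\R^\Lambda$, we have
$\Cov_{\mu_{K,h}}(\sigma_x,\sigma_y)\le G_K(x,y)$.
\item[(F3)] \emph{The Lebowitz and tree diagram bounds} \cite{Leb74,Aiz82}. With
$G=G_K$, define $U_4$ by
\[
  \Cov_{\mu_{K,0}}(\sigma_x\sigma_y,\sigma_u\sigma_v)
  =G(x,u)G(y,v)+G(x,v)G(y,u)+U_4 .
\]
Then $-2\sum_wG(x,w)G(y,w)G(u,w)G(v,w)\le U_4\le0$.
\end{itemize}
We also use two facts about the model \eqref{eq:mu}.
\begin{itemize}
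\item[(F4)] We have $\chi(\beta_c)=\infty$. If $\sum_xG_{\beta_c}(x)^2<\infty$,
then $\chi(\beta)\asymp(\beta_c-\beta)^{-1}$ for $\beta<\beta_c$
\cite{Aiz82,AG83,AF88}.
\item[(F5)] For $\beta>\beta_c$, we have $\inf_xG_\beta(x)>0$. Indeed, the
spontaneous magnetisation is then positive \cite{ABF87}, and the free state is
the average of the plus and minus states \cite{Rao20}.
\end{itemize}
Fact (F5) is needed only for Theorem~\ref{thm:ordered}.

\subsection{The cost of a removal}

The following proposition is the stochastic localisation bound of \cite{CE22},
combined with (F2) as in \cite{BD24}. We give the proof because
Theorem~\ref{thm:sharp} depends on its exact constant.

\begin{proposition}\label{prop:removal}
Let $Q$ be positive semi-definite, and suppose that $K$ and $K-Q$ are
ferromagnetic. Then
\begin{equation}\label{eq:removal}
  \log\tau^*(K)\le\log\tau^*(K-Q)+\|Q\|\int_0^1\|G_{K-sQ}\|\,ds .
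\end{equation}
In particular, if $W$ is symmetric with zero diagonal and $0\le W_{xy}\le K_{xy}$
for $x\neq y$, then
\begin{equation}\label{eq:removal2}
  \log\tau^*(K)\le\log\tau^*(K-W)+2\|W\|\,\|G_K\| .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $Q\ne0$. Fix $h$ and $f>0$. Let $\sigma$ have law $\mu=\mu_{K,h}$,
and let $Y_s=sQ^{1/2}\sigma+B_s$, where $B$ is an independent standard Brownian
motion in $\R^\Lambda$. By Bayes' formula, the law of $\sigma$ given
$(Y_r)_{r\le s}$ is
\[
  \nu_s=\mu_{K-sQ,\;h+Q^{1/2}Y_s}.
\]
Let $m_s=\nu_s(\sigma)$ denote its mean vector. The process
$\tilde B_s=Y_s-\int_0^sQ^{1/2}m_r\,dr$ is a Brownian motion, and It\^o's formula
gives, for every function $g$,
\[
  d\nu_s(g)=\big(Q^{1/2}\nu_s(g\,(\sigma-m_s)),\,d\tilde B_s\big).
\]
In particular, $\nu_s(f\log f)$ and $\nu_s(f)$ are bounded martingales. We set
$u_s=Q^{1/2}\nu_s(f\,(\sigma-m_s))/\nu_s(f)$ and apply It\^o's formula to
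$\nu_s(f)\log\nu_s(f)$. This gives
\begin{equation}\label{eq:entflow}
  \frac{d}{ds}\E\Ent_{\nu_s}f=-\frac12\E\big[\nu_s(f)\,\|u_s\|_2^2\big].
\end{equation}

By (F1) and (F2), in any field the covariance matrix of the model with couplings
$K-sQ$ has entries between $0$ and those of $G_{K-sQ}$. Its norm is therefore at
most $\|G_{K-sQ}\|$. Let $\kappa_s=\|Q\|\,\|G_{K-sQ}\|$. The function
$v\mapsto\log\nu_s(e^{(v,Q^{1/2}(\sigma-m_s))})$ vanishes at $0$ together with its
gradient, and its Hessian has norm at most $\kappa_s$. It is therefore at most
$\frac12\kappa_s\|v\|_2^2$. The variational formula for entropy now gives
\[
  \frac{\Ent_{\nu_s}f}{\nu_s(f)}
  \ge\sup_v\Big((v,u_s)-\frac12\kappa_s\|v\|_2^2\Big)
  =\frac{\|u_s\|_2^2}{2\kappa_s}.
\]
The derivative in \eqref{eq:entflow} is thus at least
$-\kappa_s\E\Ent_{\nu_s}f$, and hence
\begin{equation}\label{eq:gronwall}
  \Ent_\mu f\le e^{\int_0^1\kappa_sds}\,\E\Ent_{\nu_1}f
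  \le e^{\int_0^1\kappa_sds}\,\tau^*(K-Q)\sum_x\E\,\nu_1(\Ent_xf).
\end{equation}
In the last expression, the conditional entropy is that of $\nu_1$.

For any measure $\nu$, we have $\nu(\Ent_xf)=\inf_g\nu(f\log(f/g)-f+g)$, where the
infimum is over positive $g$ that do not depend on $\sigma_x$. This is a concave
function of $\nu$. Since $\E\nu_1=\mu$, the last sum in \eqref{eq:gronwall} is at
most $\sum_x\mu(\Ent_xf)$. This proves \eqref{eq:removal}.

For \eqref{eq:removal2}, we take $Q=W+\|W\|I$. This is positive semi-definite with
norm at most $2\|W\|$, and $\|G_{K-sQ}\|\le\|G_K\|$ by (F1).
\end{proof}

\section{The generated mass}\label{sec:mass}

By the mass of a model we mean its inverse susceptibility. This section collects
the estimates that are needed for the main results. The first concerns the mass
generated by a free boundary. We write $S_\Lambda=\sum_{x\in\Lambda}\sigma_x$.

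\begin{theorem}[Mass of a free box]\label{thm:box}\leavevmode
\begin{enumerate}
\item[(i)] For $\alpha<d$ and $\beta\le\beta_c$, we have
$\chi_{\Lambda_R}(\beta)\le\min\{\chi(\beta),CR^\alpha\}$.
\item[(ii)] For $\alpha<1$ and $\beta\le\beta_c$, we have
$\chi_{\Lambda_R}(\beta)^{-1}\asymp\chi(\beta)^{-1}+R^{-\alpha}$.
\item[(iii)] For $\alpha<1$ and $\beta>\beta_c$, there is a $c_\beta>0$ such that
$\mu_{\Lambda_R,\beta,0}(S_{\Lambda_R}^2)\ge c_\beta R^{2d}$ for all $R$.
\item[(iv)] For the hierarchical model with $\alpha<d$, the susceptibility $X_j$
of a $j$-block with FBC obeys $\beta L^{-\alpha j}X_j\le\kappa$ for
$\beta\le\beta_c$, and $X_j\ge cL^{\alpha j}$ at $\beta_c$.
\end{enumerate}
\end{theorem}

The next theorem states that a mass of the same order is generated in infinite
volume when the couplings are cut off at distance $r$. Let
$J^r(x)=J(x)\one_{|x|\le r}$.

\begin{theorem}[Mass of the truncated model]\label{thm:trunc}
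For $\alpha<1$, $\beta\le\beta_c$ and $r\ge1$, we have
$\chi[\beta J^r]\le Cr^\alpha$.
\end{theorem}

To obtain the correct amplitude we remove positive semi-definite kernels. For
$k\ge0$, let
\begin{equation}\label{eq:qk}
  p_k=2^{-dk}\one_{\Lambda_{2^k}},\qquad q_k(x)=\sum_yp_k(y)p_k(x+y).
\end{equation}
Then $\sum_xq_k(x)=1$ and $0\le q_k(x)\le2^{-dk}\one_{|x|<2^k}$. On any finite
set, the matrix $q_k(x-y)$ is positive semi-definite with norm at most $1$. It is
a translation-invariant substitute for the projection onto the zero mode of a
block. Given $\theta>0$, let $t_k=\theta2^{-\alpha k}$. For $s\in(0,t_0]$, define
$k(s)$ by $t_{k(s)+1}<s\le t_{k(s)}$, and set
\begin{equation}\label{eq:Qt}
  Q_t=\int_0^tq_{k(s)}\,ds\qquad(0\le t\le t_0).
\end{equation}
For $x\ne0$, we have $Q_t(x)\le\theta\sum_{2^k>|x|}2^{-(d+\alpha)k}$. By
\eqref{eq:J}, we can therefore fix $\theta$ so that
$Q_t(x)\le\frac12\beta_cJ(x)$ for all $x\neq0$. Then $\beta J-Q_t$ is
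ferromagnetic for $\beta\ge\frac12\beta_c$.

\begin{theorem}[Amplitude of the mass]\label{thm:amp}
Under the hypotheses of Theorem~\ref{thm:sharp}, $\sum_xG_{\beta_c}(x)^2$ is
finite. With $\delta=(d-2\alpha)/\alpha$, there are $k_0$ and $C$ such that
\begin{equation}\label{eq:amp}
  \chi[\beta J-Q_t]\le\frac1t+Ct^{\delta-1}
  \qquad(0<t\le t_{k_0},\ \tfrac12\beta_c\le\beta<\beta_c).
\end{equation}
\end{theorem}

The last estimate replaces Theorem~\ref{thm:box}(ii) when $\alpha\ge1$. Let
$\Theta_R(\beta)$ be the supremum of $\trel(\mu_{\Lambda,\beta,h})$ over all
$\Lambda\subset\Lambda_R$ and all $h$.

\begin{proposition}\label{prop:knabe}
For $\alpha<2$ and $\beta\le\beta_c$, we have
$\Theta_R(\beta)\ge c\,(\chi(\beta)^{-1}+R^{-\alpha})^{-1}$.
\end{proposition}

\section{Proof of main results}\label{sec:main}

In this section we assume the results of Section~\ref{sec:mass}.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
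For $k\ge0$, let $K_k$ be the matrix of $\beta J^{2^k}$ on $\Lambda$, and let
$K_{-1}=0$. For large $k$, $K_k$ is the full coupling matrix. The difference
$W_k=K_k-K_{k-1}$ has row sums at most $C2^{-\alpha k}$ by \eqref{eq:J}, so
$\|W_k\|\le C2^{-\alpha k}$. By (F1) and Theorem~\ref{thm:trunc},
\[
  \|G_{K_k}\|\le\min\{\chi_\Lambda(\beta),\,C2^{\alpha k}\}.
\]
We apply \eqref{eq:removal2} at each scale and use $\tau^*(0)=1$. This gives
\[
  \log\sup_h\tau(\mu_{\Lambda,\beta,h})
  \le C\sum_{k\ge0}\min\{1,2^{-\alpha k}\chi_\Lambda(\beta)\}
  \le C\big(1+\log\chi_\Lambda(\beta)\big),
\]
which is \eqref{eq:poly}. The bounds \eqref{eq:poly-box} follow from
Theorem~\ref{thm:box}(i) and \eqref{eq:relations}. The lower bound follows from
\eqref{eq:linear}, Theorem~\ref{thm:box}(ii) and $\chi(\beta_c)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ordered}]
Constants in this proof depend on $\beta$. By \eqref{eq:relations}, it suffices to
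consider $\trel$. We write $\mu=\mu_{\Lambda_R,\beta,0}$ and $S=S_{\Lambda_R}$.

For the lower bound, let $\beta'=\frac12(\beta+\beta_c)$ and
$b=(\beta-\beta')c_JR^{-d-\alpha}$. Let $\mu'$ be the zero-field model on
$\Lambda_R$ with couplings $\beta J(x-y)-b$. These are at least $\beta'J(x-y)$ for
$x\neq y$, so $\mu'(S^2)\ge cR^{2d}$ by (F1) and Theorem~\ref{thm:box}(iii). Since
$\mu\propto e^{bS^2/2}\mu'$, Jensen's inequality gives
\[
  \mu(|S|\le2)\le\frac{e^{2b}}{\mu'(e^{bS^2/2})}
  \le e^{2b-\frac12b\mu'(S^2)}\le Ce^{-cR^{d-\alpha}} .
\]
The function $f=\operatorname{sgn}(S)$ has variance $1-\mu(S=0)$, and
$\Var_xf\le\one_{|S|\le2}$. Therefore $\trel\ge cR^{-d}e^{cR^{d-\alpha}}$ for
large $R$.

For the upper bound, let $\Theta(k)$ be the largest relaxation time, with FBC, of
a subset of a cube of side $2^k$. We cut the cube into $2^d$ cubes of side
$2^{k-1}$. The couplings between different subcubes have total weight
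\[
  a\le\beta\sum_{|z|\le2^k}J(z)\,d|z|\,2^{(d-1)k}\le C2^{(d-\alpha)k}.
\]
Their deletion changes the probability of each configuration by a factor between
$e^{-2a}$ and $e^{2a}$. Both $\Var_\mu f$ and $\mu(\Var_xf)$ are infima of
expectations $\mu((f-g)^2)$, so $\trel$ changes by a factor of at most $e^{4a}$.
The relaxation time of a product is the largest relaxation time of its factors.
Hence $\log\Theta(k)\le\log\Theta(k-1)+C2^{(d-\alpha)k}$. Since $\Theta(0)=1$,
summation over $k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
In view of \eqref{eq:relations} and \eqref{eq:linear}, only the last inequality
of \eqref{eq:sharp} needs proof. For $\beta<\frac12\beta_c$, it follows from
\eqref{eq:removal2} with $W=K=\beta J$. The case $\beta=\beta_c$ follows from the
case $\beta<\beta_c$ by taking a limit in \eqref{eq:ineqs}, with $\Lambda$, $h$
and $f$ fixed. So let $\frac12\beta_c\le\beta<\beta_c$.

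Let $n$ be the least integer $n\ge k_0$ with $t_n\le1/\chi_\Lambda(\beta)$. We
remove the couplings in three stages, with all kernels restricted to $\Lambda$.

First we apply \eqref{eq:removal} with $K=\beta J$ and $Q=Q_{t_n}$. The cost, that
is, the last term of \eqref{eq:removal}, is at most $t_n\chi_\Lambda(\beta)\le1$.

Next, for $k=n-1,\dots,k_0$, we apply \eqref{eq:removal} with
$K=\beta J-Q_{t_{k+1}}$ and $Q=(t_k-t_{k+1})q_k$. By Theorem~\ref{thm:amp}, the
total cost of these steps is at most
\[
  \int_{t_n}^{t_{k_0}}\chi[\beta J-Q_t]\,dt
  \le\log\frac{t_{k_0}}{t_n}+C\le\log\chi_\Lambda(\beta)+C .
\]
The last inequality holds because either $n=k_0$, or else
$t_n=2^{-\alpha}t_{n-1}>2^{-\alpha}/\chi_\Lambda(\beta)$.

Finally, we remove all remaining couplings with \eqref{eq:removal2}. The cost is
at most $C\chi[\beta J-Q_{t_{k_0}}]\le C$. The sum of the three costs gives
\eqref{eq:sharp}.

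By (F1), $\chi_\Lambda\le\chi_{\Lambda_R}$ for $\Lambda\subset\Lambda_R$, so
\eqref{eq:sharp} implies $\Theta_R(\beta)\le C\chi_{\Lambda_R}(\beta)$. Together
with Proposition~\ref{prop:knabe} and Theorem~\ref{thm:box}(i), this shows that
$\chi_{\Lambda_R}(\beta)^{-1}\asymp\chi(\beta)^{-1}+R^{-\alpha}$. By
Theorem~\ref{thm:amp} and (F4), $\chi(\beta)^{-1}\asymp\beta_c-\beta$. This proves
\eqref{eq:sharp-box}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hier}]
Let $P_j$ be the orthogonal projection that averages over $j$-blocks, and let
$b_j=\beta L^{-\alpha j}$. The couplings between pairs with $j_{xy}=j$ form the
matrix $b_j(P_j-L^{-d}P_{j-1})$. The matrix $Q=b_j(P_j-L^{-d}P_{j-1}+L^{-d}I)$ has
the same off-diagonal entries, and its eigenvalues lie in
$\{0,b_jL^{-d},b_j\}$. We apply \eqref{eq:removal} with this $Q$, for
$j=N,\dots,1$ in turn. At step $j$, the model is a product over $j$-blocks, and
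$\|G_{K-sQ}\|\le X_j$ by (F1). By Theorem~\ref{thm:box}(iv),
\[
  \log\tau\le\sum_{j=1}^Nb_jX_j\le\kappa N .
\]
The lower bound follows from Theorem~\ref{thm:box}(iv) and the test functions
used for \eqref{eq:linear}.
\end{proof}

\section{Free boundaries: proof of Theorems~\ref{thm:box} and \ref{thm:trunc}}
\label{sec:fbc}

\subsection{The zero mode of a block}

The following lemma is a version of Dyson's recursion \cite{Dys69}. It states
that when blocks are joined, almost all of their fluctuation passes into the zero
mode of their union.

\begin{lemma}\label{lem:dyson}
Consider a zero-field ferromagnet on $n$ sites, and let $X$ be the second moment
of its total spin divided by $n$. Take $M\ge2$ copies, and join each pair of
spins in different copies by the coupling $b/(Mn)$, where $b>0$. Let $X'$ be the
second moment of the total spin of the new system divided by $Mn$. Then
\[
  X'\ge MX-\frac{M-1}b .
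\]
\end{lemma}

\begin{proof}
Let $u_i$ be $n^{-1/2}$ times the total spin of the $i^{\rm th}$ copy, and let
$\bar u$ be the average of $u_1,\dots,u_M$. The new couplings contribute
\[
  \frac b{2M}\sum_{i\ne j}u_iu_j
  =-\frac b2\sum_i(u_i-\bar u)^2+\frac b2\Big(1-\frac1M\Big)\sum_iu_i^2
\]
to the exponent. The law of $u$ is therefore proportional to
$e^{-\frac b2\sum_i(u_i-\bar u)^2}\prod_i\nu(du_i)$, for a finitely supported
measure $\nu$. For $a\in\R^M$ with $\sum_ia_i=0$, let
\[
  Z(a)=\int e^{-\frac b2\sum_i(u_i+a_i-\bar u)^2}\prod_i\nu(du_i)
  =\sqrt{\frac{bM}{2\pi}}\int_\R\prod_iF(y-a_i)\,dy,
\]
where $F(y)=\int e^{-\frac b2(u-y)^2}\nu(du)$. By H\"older's inequality,
$Z(a)\le Z(0)$. Equivalently, $\E e^{-b(a,u)}\le e^{b\|a\|_2^2/2}$. The terms of
second order in $a$ give $\E(a,u)^2\le\|a\|_2^2/b$. We sum this over an
orthonormal basis of the zero-sum subspace, and obtain
$\E\sum_i(u_i-\bar u)^2\le(M-1)/b$. Finally,
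\[
  X'=M\,\E\bar u^2=\sum_i\E u_i^2-\E\sum_i(u_i-\bar u)^2 ,
\]
and $\E u_i^2\ge X$ by (F1).
\end{proof}

For the model \eqref{eq:mu} and integers $\ell\ge1$, let
\[
  X(\ell)=\ell^{-d}\mu_{\Lambda_\ell,\beta,0}(S_{\Lambda_\ell}^2),\qquad
  T(\ell)=\sum_{y\in B_\ell}\mu_{B_\ell,\beta,0}(\sigma_0\sigma_y).
\]
By (F1), $\ell^dX(\ell)$ increases with $\ell$, and $T(\ell)$ increases to
$\chi(\beta)$. Also,
\begin{equation}\label{eq:XT}
  X(\ell)\le\chi_{\Lambda_\ell}(\beta)\le T(\ell)\le2^dX(4\ell).
\end{equation}
The first inequality uses the constant test vector. The second holds because
$\Lambda_\ell\subset x+B_\ell$ for each $x\in\Lambda_\ell$, so that each row sum
is at most $T(\ell)$. The third holds because $x+B_\ell\subset\Lambda_{4\ell}$ for
$(2\ell)^d$ points $x$.

\begin{lemma}\label{lem:dichotomy}
Let $\alpha<d$ and $\beta>0$, and set
$a=2^\alpha(2^d-1)/(\beta c_J(2^d-2^\alpha))$. Either
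\begin{equation}\label{eq:small}
  X(\ell)\le a\ell^\alpha\quad\text{for all $\ell\ge1$},
\end{equation}
or there is a $c_\beta>0$ such that $X(R)\ge c_\beta R^d$ for all $R$. For
$\beta\le\beta_c$, \eqref{eq:small} holds.
\end{lemma}

\begin{proof}
The box $\Lambda_{2\ell}$ consists of $M=2^d$ translates of $\Lambda_\ell$. The
couplings between them are at least $\beta c_J(2\ell)^{-d-\alpha}$. By (F1) and
Lemma~\ref{lem:dyson} with $b=\beta c_J(2\ell)^{-\alpha}$,
\[
  X(2\ell)-a(2\ell)^\alpha\ge2^d\big(X(\ell)-a\ell^\alpha\big).
\]
If \eqref{eq:small} fails at some $\ell$, then iteration gives
$X(2^k\ell)\ge c_\beta2^{dk}$ for all $k$. The second alternative follows, since
$R^dX(R)$ is increasing and $X\ge1$. For $\beta<\beta_c$ this alternative is
excluded by $X(R)\le\chi(\beta)$. For each $\ell$, both sides of \eqref{eq:small}
are continuous in $\beta$, so it holds also at $\beta_c$.
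\end{proof}

\subsection{A finite-size criterion}

We use the Simon--Lieb inequality \cite{Sim80,Lie80} in a form which allows the
second point to lie inside the cut. It follows quickly from (F2).

\begin{lemma}\label{lem:SL}
Let $K$ be ferromagnetic on $\Lambda$, let $x\in V\subset\Lambda$, and let $G^V$
be the two-point function of the restriction of $K$ to $V$. For all
$y\in\Lambda$,
\[
  G_K(x,y)\le G^V(x,y)\one_{y\in V}
  +\sum_{u\in V}\sum_{v\in\Lambda\setminus V}G^V(x,u)K_{uv}G_K(v,y).
\]
\end{lemma}

\begin{proof}
Conditionally on the spins $\eta$ outside $V$, the spins in $V$ form a
ferromagnet in the field $h_u=\sum_{v\notin V}K_{uv}\eta_v$. Let $m(\eta)$ be the
conditional mean of $\sigma_x$, which is defined for all real $\eta$. By (F2),
$\partial m/\partial\eta_v\le c_v=\sum_{u\in V}G^V(x,u)K_{uv}$. Hence
$\sum_{v\notin V}c_v\sigma_v-m$ is an increasing function of $\sigma$, and the FKG
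inequality gives $\Cov(m,\sigma_y)\le\sum_{v\notin V}c_vG_K(v,y)$. The difference
$G_K(x,y)-\Cov(m,\sigma_y)$ is the mean of the conditional covariance of
$\sigma_x$ and $\sigma_y$. This vanishes for $y\notin V$, and by (F2) it is at
most $G^V(x,y)$ for $y\in V$.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $\tilde J$ be an even kernel with $0\le\tilde J\le J$, and let
$\omega_\ell=\beta\sum_z\tilde J(z)\min\{1,|z|/\ell\}$. If
$\omega_\ell T(2\ell)\le\frac12$, then $\chi[\beta\tilde J]\le2T(2\ell)$.
\end{lemma}

\begin{proof}
Let $K$ be the matrix of $\beta\tilde J$ on a finite set $\Lambda$. Let $F$ be the
largest row sum of $G_K$. After a translation, we may assume that it is attained
at $x=0$. Let $g(u)=\mu_{B_{2\ell},\beta,0}(\sigma_0\sigma_u)$. For
$\ell\le k<2\ell$, we apply Lemma~\ref{lem:SL} with $V=B_k\cap\Lambda$, sum over
$y$, and use (F1). This gives
\[
  F\le T(2\ell)+F\sum_{u\in B_k}\sum_{v\notin B_k}g(u)\beta\tilde J(v-u).
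\]
A given pair $(u,v)$ occurs for at most $\min\{\ell,|u-v|\}$ of the $\ell$ values
of $k$. We average over $k$ and obtain $F\le T(2\ell)+F\omega_\ell T(2\ell)$. Thus
$F\le2T(2\ell)$, uniformly in $\Lambda$.
\end{proof}

\subsection{The truncated model}

For $k\ge1$, let $\Delta_k=G[\beta J^{2^k}]-G[\beta J^{2^{k-1}}]$. By (F1) and
monotone convergence, $\Delta_k\ge0$ and
\begin{equation}\label{eq:decomp}
  G_\beta=G[\beta J^{2^k}]+\sum_{i>k}\Delta_i\qquad(k\ge0).
\end{equation}
This is a decomposition of the interacting two-point function over scales.

\begin{proposition}\label{prop:trunc}
Let $\alpha<1$, and suppose that \eqref{eq:small} holds at $\beta$. Then, with a
$\beta$-dependent constant $C$, for all $r\ge1$ and $k\ge1$,
\begin{equation}\label{eq:Delta}
  \chi[\beta J^r]\le Cr^\alpha,\qquad
  \|\Delta_k\|_1\le C2^{\alpha k},\qquad
  \|\Delta_k\|_\infty\le C2^{-(d-\alpha)k}.
\end{equation}
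\end{proposition}

\begin{proof}
By \eqref{eq:XT} and \eqref{eq:small}, $T(2\ell)\le C\ell^\alpha$. For
$\tilde J=J^r$, since $\alpha<1$, we have
\[
  \omega_\ell\le\frac\beta\ell\sum_{|z|\le r}|z|J(z)\le\frac{Cr^{1-\alpha}}\ell,
  \qquad\text{so}\qquad
  \omega_\ell T(2\ell)\le C\Big(\frac r\ell\Big)^{1-\alpha}.
\]
We take $\ell=\lceil C'r\rceil$ with $C'$ large. Then Lemma~\ref{lem:criterion}
gives the first bound. The second follows from $\Delta_k\le G[\beta J^{2^k}]$.

For the third bound, we work on a finite set. Let
$W=\beta(J^{2^k}-J^{2^{k-1}})$, and let $G_s$ be the two-point function for the
couplings $\beta J^{2^{k-1}}+sW$, with $s\in[0,1]$. By the upper bound in (F3),
\[
  \frac{d}{ds}G_s(x,y)\le\sum_{u,v}G_s(x,u)W(u-v)G_s(v,y)
  \le\|W\|_\infty\,\chi[\beta J^{2^k}]^2\le C2^{-(d+\alpha)k}2^{2\alpha k}.
\]
We integrate over $s$ and let the finite set increase to $\Z^d$.
\end{proof}

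\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
By Lemma~\ref{lem:dichotomy}, Proposition~\ref{prop:trunc} applies at $\beta_c$.
The bound for smaller $\beta$ follows from (F1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:box}}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
(i) This follows from \eqref{eq:XT}, from \eqref{eq:small} at $\beta_c$, and from
monotonicity in $\beta$.

\smallskip\noindent
(ii) We apply Lemma~\ref{lem:criterion} with $\tilde J=J$, for which
$\omega_\ell\le C\ell^{-\alpha}$. Either $\omega_\ell T(2\ell)>\frac12$, or
$T(2\ell)\ge\frac12\chi(\beta)$. In both cases
$T(2\ell)\ge c\min\{\ell^\alpha,\chi(\beta)\}$. For $R\ge8$, let
$\ell=\lfloor R/8\rfloor$. Then \eqref{eq:XT} gives
\[
  \chi_{\Lambda_R}(\beta)\ge X(R)\ge2^{-d}X(8\ell)\ge4^{-d}T(2\ell).
\]
For $R<8$ we use $\chi_{\Lambda_R}\ge1$. With (i), this proves (ii).

\smallskip\noindent
(iii) Suppose that \eqref{eq:small} holds at some $\beta>\beta_c$. By
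\eqref{eq:decomp} and \eqref{eq:Delta}, with a $\beta$-dependent $C$,
\[
  \sum_{|x|\le2^k}G_\beta(x)
  \le C2^{\alpha k}+C2^{dk}\sum_{i>k}2^{-(d-\alpha)i}\le C2^{\alpha k}.
\]
This contradicts (F5). Hence the second alternative of
Lemma~\ref{lem:dichotomy} holds, and this is (iii).

\smallskip\noindent
(iv) By symmetry, all row sums of the two-point function of a $j$-block are
equal. Their common value is the norm $X_j$, and it is also $L^{-dj}$ times the
second moment of the total spin. Lemma~\ref{lem:dyson}, with $M=L^d$ and
$b=\beta L^{-\alpha j}$, gives
\[
  X_j-\frac\kappa\beta L^{\alpha j}
  \ge L^d\Big(X_{j-1}-\frac\kappa\beta L^{\alpha(j-1)}\Big).
\]
If the left-hand side is positive for some $j$, then $X_j$ is unbounded. This
proves the upper bound for $\beta<\beta_c$, and by continuity at $\beta_c$. Since
$X_0=1$, it also shows that $\beta_c$ is finite.

For the lower bound, the couplings from a site to the exterior of its $j$-block
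have total weight at most $\beta CL^{-\alpha j}$. We apply Lemma~\ref{lem:SL} with
$V$ a $j$-block, and obtain $X_N\le X_j+\beta CL^{-\alpha j}X_jX_N$ for $N\ge j$.
The case $j=0$ shows that $\beta_c>0$. If $\beta CL^{-\alpha j}X_j<1$ at
$\beta_c$, then the same holds at some larger $\beta$, and $X_N$ is bounded
there. This contradicts the definition of $\beta_c$.
\end{proof}

\section{The amplitude of the mass: proof of Theorem~\ref{thm:amp}}
\label{sec:amplitude}

The discrepancy between the generated mass and the removed weight is controlled
by the smeared bubble diagram
\begin{equation}
  e_k=\sum_{u,v}q_k(u-v)G_{\beta_c}(u)G_{\beta_c}(v)=\|p_k*G_{\beta_c}\|_2^2 .
\end{equation}

\begin{lemma}\label{lem:bubble}
Under the hypotheses of Theorem~\ref{thm:sharp}, $e_k\le C2^{-(d-2\alpha)k}$ for
all $k\ge0$.
\end{lemma}

\begin{proof}
Suppose first that $\alpha<1$. By \eqref{eq:Delta} at $\beta_c$,
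$\|\Delta_i\|_2^2\le\|\Delta_i\|_1\|\Delta_i\|_\infty\le C2^{-(d-2\alpha)i}$. By
\eqref{eq:decomp} and Young's inequality,
\[
  e_k^{1/2}\le\|p_k\|_2\,\chi[\beta_cJ^{2^k}]+\sum_{i>k}\|\Delta_i\|_2
  \le C2^{-(d-2\alpha)k/2},
\]
where we used $\|p_k\|_2^2=2^{-dk}$ and $d>2\alpha$.

Suppose instead that \eqref{eq:IR} holds. For $\frac12\beta_c\le\beta<\beta_c$, we
use Parseval's formula and split the integral at $|\xi|=2^{-k}$. Since
$|\hat p_k|\le1$, this gives
\[
  \|p_k*G_\beta\|_2^2
  \le C\int_{|\xi|\le2^{-k}}|\xi|^{-2\alpha}d\xi+C2^{2\alpha k}\|p_k\|_2^2
  \le C2^{-(d-2\alpha)k}.
\]
As $\beta\uparrow\beta_c$, the function $G_\beta$ increases to $G_{\beta_c}$, and
the result follows by monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
The case $k=0$ of Lemma~\ref{lem:bubble} states that $\sum_xG_{\beta_c}(x)^2$ is
finite. We choose $k_0$ so that $e_k\le\frac12$ for $k\ge k_0$. Fix
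$\beta\in[\frac12\beta_c,\beta_c)$. Let $\langle\cdot\rangle_t$ denote the
infinite-volume free state with couplings $\beta J-Q_t$, and let $G_t$ and
$\chi_t$ be its two-point function and susceptibility. By (F1),
$G_t\le G_{\beta_c}$, and $\chi_t\le\chi(\beta)<\infty$ is non-increasing in $t$.

In finite volume, the $t$-derivative of the two-point function at $(0,x)$ equals
\[
  -\frac12\sum_{u,v}q_{k(t)}(u-v)\Cov(\sigma_0\sigma_x,\sigma_u\sigma_v)
\]
for almost every $t$. By (F1), each covariance is nonnegative and converges as
$\Lambda\uparrow\Z^d$. We integrate in $t$, apply Fatou's lemma, and sum over
$x$. For $0\le s<t\le t_{k_0}$, this gives
\[
  \chi_s-\chi_t\ge\frac12\int_s^t\sum_{x,u,v}q_{k(r)}(u-v)
  \langle\sigma_0\sigma_x;\sigma_u\sigma_v\rangle_r\,dr ,
\]
where the semicolon denotes covariance. We insert the lower bound of (F3), which
passes to infinite volume. Since $\sum_xq_k(x)=1$, each of the two product terms
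sums to $\chi_r^2$. The tree diagram sums to
\[
  2\sum_{x,u,v,w}q_{k(r)}(u-v)G_r(w)G_r(x-w)G_r(u-w)G_r(v-w)
  \le2\chi_r^2\,e_{k(r)} .
\]
Therefore
\[
  \chi_s-\chi_t\ge\int_s^t(1-e_{k(r)})\chi_r^2\,dr .
\]

By Lebesgue's differentiation theorem, $\frac{d}{dt}\chi_t^{-1}\ge1-e_{k(t)}$
almost everywhere. The function $\chi_t^{-1}$ is non-decreasing, so it gains at
least the integral of its derivative, and
\begin{equation}\label{eq:massamp}
  \frac1{\chi_t}\ge\frac1{\chi(\beta)}+t-\int_0^te_{k(s)}\,ds .
\end{equation}
Since $s\asymp2^{-\alpha k(s)}$, Lemma~\ref{lem:bubble} gives
$e_{k(s)}\le\min\{\frac12,Cs^\delta\}$ for $s\le t_{k_0}$. Hence
$\chi_t\le t^{-1}(1+2Ct^\delta)$, which is \eqref{eq:amp}.
\end{proof}

For comparison, the non-interacting hierarchical field of \cite{MPS23} satisfies
an exact identity: the free boundary adds a multiple of $R^{-\alpha}$ to its
inverse susceptibility. Inequality \eqref{eq:massamp} is the corresponding lower
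bound for Ising spins on $\Z^d$.

\section{The local relaxation time: proof of Proposition~\ref{prop:knabe}}
\label{sec:knabe}

Let $\Gamma\subset\Z^d$ be finite, and let $\mu=\mu_{\Gamma,\beta,0}$. In this
section, inner products and norms of functions of $\sigma$ are those of
$L^2(\mu)$. The operator $\Pi_x=1-\mu_x$ is an orthogonal projection, and
$\|\Pi_xf\|^2=\mu(\Var_xf)$. The following lemma is the usual inequality for two
projections, together with a bound on the angle between them.

\begin{lemma}\label{lem:angle}
For $x\ne y$ and every $f$,
$(\Pi_xf,\Pi_yf)\ge-\beta J(x-y)\|\Pi_xf\|\,\|\Pi_yf\|$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, it suffices to prove this conditionally on the
spins other than $\sigma_x,\sigma_y$. Let $E$ be the plane spanned by the centred
spins $\tilde\sigma_x$ and $\tilde\sigma_y$. Both projections annihilate
constants, and both act as the identity on the orthogonal complement of the
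constants and $E$. On $E$, they project onto the lines orthogonal to
$\tilde\sigma_y$ and $\tilde\sigma_x$, respectively. The cosine of the angle
between these lines is $|\varrho|$, where $\varrho$ is the correlation coefficient
of the two spins. Thus $(\Pi_xf,\Pi_yf)\ge-|\varrho|\,\|\Pi_xf\|\,\|\Pi_yf\|$.

Let $b=\beta J(x-y)$. The square $\varrho^2$ is the product of the two regression
slopes. Each slope has the form $\frac12(\tanh(h+b)-\tanh(h-b))$, which lies in
$[0,b]$. Hence $|\varrho|\le b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:knabe}]
Let $\lambda=1/\trel(\mu)$, and let $f$ be a unit vector with
$\sum_x\Pi_xf=\lambda f$. Then $\sum_x\|\Pi_xf\|^2=\lambda$. Let
$w(x)=R^{-1}\operatorname{dist}(x,\Z^d\setminus\Lambda_R)$. This function is
supported in $\Lambda_R$, takes values in $[0,1]$, and obeys $\|w\|_1\ge cR^d$.
Also,
\[
  \rho(z):=\|w-w(\cdot+z)\|_2^2\le2R^d\min\{1,|z|/R\}^2 .
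\]

For $a\in\Z^d$, let $V_a=(a+\Lambda_R)\cap\Gamma$ and
$f_a=\sum_{x\in\Gamma}w(x-a)\Pi_xf$. The function $f_a$ has conditional mean zero
given the spins outside $V_a$. By the Cauchy--Schwarz inequality and the
definition of $\Theta_R=\Theta_R(\beta)$,
\[
  (f,f_a)\le\|f_a\|\,\mu\big(\Var(f\mid\sigma_{\Gamma\setminus V_a})\big)^{1/2}
  \le\|f_a\|\Big(\Theta_R\sum_{x\in V_a}\|\Pi_xf\|^2\Big)^{1/2}.
\]
We sum over $a$ and use the Cauchy--Schwarz inequality again. This gives
\begin{equation}\label{eq:knabe1}
  \|w\|_1^2\lambda^2\le\Theta_RR^d\lambda\sum_a\|f_a\|^2 .
\end{equation}

Since $\sum_aw(x-a)w(y-a)=\|w\|_2^2-\frac12\rho(x-y)$, Lemma~\ref{lem:angle} gives
\begin{align}
  \sum_a\|f_a\|^2
  &=\|w\|_2^2\lambda^2-\frac12\sum_{x\neq y}\rho(x-y)(\Pi_xf,\Pi_yf)\notag\\
  &\le R^d\lambda^2+\frac{\beta\lambda}2\sum_z\rho(z)J(z)
  \le CR^d\lambda(\lambda+R^{-\alpha}),\label{eq:knabe2}
\end{align}
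where the last step uses $\alpha<2$. It follows from
\eqref{eq:knabe1}--\eqref{eq:knabe2} that $\Theta_R(\lambda+R^{-\alpha})\ge c$.
Finally, we take $\Gamma=\Lambda_{4\ell}$. By \eqref{eq:linear} and \eqref{eq:XT},
$\lambda\le2^d/T(\ell)$, and $T(\ell)\to\chi(\beta)$ as $\ell\to\infty$. This
completes the proof.
\end{proof}

\end{document}
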